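\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\Th}{\widehat{T}}
\DeclareMathOperator{\mhm}{MHM}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\GL}{GL}

\title{Additive Saturation for Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every point of a moment cone lies within an explicit zonotope of an actual highest weight. We deduce that the holes of the Kronecker semigroup lie at polynomial distance from the boundary of its cone, and that almost all triples in the cone are saturated. The main tool is the global generation of the lowest piece of the Hodge filtration on a flag variety.
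\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a connected complex reductive group, with a maximal torus $T$ contained in a Borel subgroup $B$. Let $V$ be a finite-dimensional representation of $G$ and let $X \subset V$ be a closed irreducible $G$-stable cone. The highest weights of $\mb{C}[X]$ form a finitely generated semigroup $S(X) \subset \mb{X}^*(T)$. Writing $\Lambda(X)$ for the group and $\Sigma(X)$ for the real convex cone that it generates, we have
\[ S(X) \subset \Lambda(X) \cap \Sigma(X). \]
By theorems of Mumford and Brion (\cite{Ness}, \cite{Brion}), the \emph{moment cone} $\Sigma(X)$ can be read off from the image of the moment map. The semigroup itself is much harder to describe. Points of $\Lambda(X) \cap \Sigma(X)$ outside $S(X)$ are called \emph{holes}, and the \emph{saturation problem} asks us to control them. The same definitions make sense for the restriction of irreducible representations to a reductive subgroup.

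There are no holes for tensor products of representations of $\GL_n$ (\cite{KT}) or, by a recent preprint, of $\mathrm{Spin}(2n)$ (\cite{Spin}). For tensor products in any type, the holes disappear after dilation by an explicit factor (\cite{KM}). Several other branching problems are treated in \cite{PR} and \cite{Fei}. All of these results use special features of the problem at hand.

The standard example without such features is $G = \GL_n^3$ and $X = V$, where $V^* = \mb{C}^n \otimes \mb{C}^n \otimes \mb{C}^n$. Here $S(V)$ consists of the triples of partitions with at most $n$ rows whose \emph{Kronecker coefficient} $g(\lambda, \mu, \nu)$ is non-zero. Membership in the cone is in $\mathrm{NP} \cap \mathrm{coNP}$ (\cite{BCMW}), but membership in the semigroup is NP-hard, and there are many holes (\cite{IMW}). Geometric complexity theory needs to know how far apart the two can be (\cite{BCI}, \cite{BI}). Mulmuley's saturation hypothesis \cite{Mulmuley}, as revised after the counterexamples of \cite{BOR}, predicts that the failure of saturation is polynomially bounded for every triple, and that there is no failure at all for almost every triple. This leads to the following additive form of the saturation problem.

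\begin{problem}
Is every point of $\Sigma(X)$ within a distance of $S(X)$ that is polynomial in $\dim V$ and the size of the weights of $V$, uniformly in $X$? In the Kronecker case, does every hole lie within a polynomial distance of the boundary of the cone?
\end{problem}

Two kinds of estimate are known for general $X$. Finite generation bounds the distance from $\Sigma(X)$ to $S(X)$ by a constant. However, the available degree bounds for generators (\cite{Derksen}; see also \cite{BFGOWW}) are exponential in $\dim G$. Spectrum estimation and its generalizations (\cite{KW}, \cite{CM}, \cite{CHM}, \cite{BCV}) depend polynomially on the group, but in degree $k$ they give an error of order $\sqrt{k \log k}$, which is unbounded. In this paper, we answer both parts of the problem in the affirmative. The answer to the first part is a single formula, valid for every group and with no condition on the degree or the singularities of $X$.

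\subsection{Main results}

Let $w_1, \ldots, w_N$ be the weights of $V^*$, listed with multiplicity, and consider the zonotope
\[ Z(V) = \Big\{ \sum_{j} t_j w_j \;\Big|\; 0 \leq t_j \leq 1 \Big\} \subset \mb{X}^*(T) \otimes \mb{R}. \]

\begin{thm} \label{thm:zonotope}
For every closed irreducible $G$-stable cone $X \subset V$, we have
\[ \Sigma(X) \subset S(X) + Z(V). \]
\end{thm}

If $G$ is a torus, this is the rounding step in the proof of Gordan's lemma. In general there is nothing to round, since the generators of $S(X)$ are not among the $w_j$ and are usually unknown.

For $X \neq 0$ and $k \geq 1$, let $\Delta_k(X)$ be the set of points $\mu/k$ with $\mu$ a highest weight of $\mb{C}[X]_k$. The closure of the union of these sets is the \emph{moment polytope} $\Delta(X)$.

\begin{cor} \label{cor:rate}
Fix any norm on $\mb{X}^*(T) \otimes \mb{R}$ and let $\delta$ be the diameter of $\{w_1, \ldots, w_N\}$. For all $k \geq 1$, every point of $\Delta(X)$ is within distance $N\delta/k$ of $\Delta_k(X)$.
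\end{cor}

The order $1/k$ cannot be improved unless $\Delta(X)$ is a point, because $\Delta_k(X)$ lies in $\frac{1}{k}\mb{X}^*(T)$.

For branching problems we obtain the optimal error term. Suppose that $G$ is a subgroup of a connected reductive group $\Gh$ with maximal torus $\Th \supset T$, Weyl group $W$ and flag variety $\mc{B}$. Let $\rho$ be the half-sum of the positive roots of $\Gh$, and let $p$ denote restriction of weights from $\Th$ to $T$. For a closed irreducible $G$-stable subvariety $Y \subset \mc{B}$ and a dominant $\lambda \in \mb{X}^*(\Th)$, put
\[ V_Y(\lambda) = \mathrm{im}\big(\Gamma(\mc{B}, \mc{O}(\lambda)) \to \Gamma(Y, \mc{O}(\lambda))\big). \]
Thus $V_{\mc{B}}(\lambda)$ is the irreducible $\Gh$-module of highest weight $\lambda$, restricted to $G$.

\begin{thm} \label{thm:branching}
Let $\mu \in \mb{X}^*(T) \otimes \mb{Q}$. Suppose that there is an $m \geq 1$ such that $m(\lambda + \rho)$ is integral and $m\mu$ is a highest weight of the $G$-module $V_Y(m(\lambda + \rho))$. Then $V_Y(\lambda)$ has a highest weight $\mu'$ with
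\[ \mu - \mu' \in p(\Conv(W\rho)). \]
\end{thm}

When $Y = \mc{B}$ and $\lambda = 0$, we must have $\mu' = 0$, while $\mu$ can be any dominant vertex of $p(\Conv(W\rho))$. So for no pair $G \subset \Gh$ can this polytope be replaced by a smaller convex set stable under the Weyl group of $G$. For $Y = \mc{B}$, estimates of this kind are closely related to Kirillov's character formula, which expresses the Duistermaat--Heckman measure as a convolution of the multiplicities with a box spline (\cite{DufloVergne}, \cite{CMZ}). That formula has no counterpart for an arbitrary subvariety.

Now return to $G = \GL_n^3$ and $V^* = \mb{C}^n \otimes \mb{C}^n \otimes \mb{C}^n$, with $n \geq 2$. Let $\Lambda \subset (\mb{Z}^n)^3$ be the lattice of triples of vectors with equal coordinate sums, and call the common sum the \emph{degree}. The \emph{unit tensor} is $\sum_i v_i \otimes v_i \otimes v_i \in V$, where $(v_i)$ is the dual of the standard basis of $\mb{C}^n$.

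\begin{thm} \label{thm:kronecker}
There is an explicit triple of partitions $\Xi$, of degree at most $3n^4$, such that the following hold for every closed irreducible $G$-stable cone $X \subset V$ containing the unit tensor.
\begin{enumerate}
\item Every point of $\Lambda \cap (\Xi + \Sigma(X))$ lies in $S(X)$.
\item For every $k \geq 1$, the proportion of the points of degree $k$ in $\Lambda \cap \Sigma(X)$ that are not in $\Xi + \Sigma(X)$ is at most $9n^5/k$.
\end{enumerate}
\end{thm}

Taking $X = V$, we find that every hole of the Kronecker semigroup is within $\ell^1$-distance $9n^4$ of the boundary of the cone. Moreover, all but a fraction $9n^5/k$ of the triples of degree $k$ in the cone satisfy $g(m\lambda, m\mu, m\nu) > 0$ for every $m \geq 1$. This is the ``almost all'' part of Mulmuley's hypothesis for Kronecker coefficients, except that we measure density at fixed $n$ and $k$ rather than by total bit length. We make no claim about the other part, which concerns triples on the boundary as well. The theorem also applies to the varieties of tensors of border rank at most $r$, for any $r \geq n$. It shows that an occurrence obstruction for border rank, in the sense of \cite{BI}, always leaves the moment cone when $\Xi$ is subtracted from it.

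Our method comes from the proof of the FPP conjecture by Davis and Mason-Brown \cite{DMB}. They twist a Hodge module on the flag variety by a negative line bundle, keeping its parameter dominant. By a theorem of Davis and Vilonen \cite{DV}, the lowest piece of the Hodge filtration still has enough sections, and these can then be multiplied by sections with a prescribed symmetry. We apply this idea to the Hodge module of a fractional power of a highest weight vector, and twist down until the parameter is almost zero. The sections that remain are forced to have weights close to that of the fractional power. The use of multiplier ideals to obtain uniform bounds goes back to \cite{ELS}, and a related degree bound for generators of test ideals appears in \cite{BMS}.

\section{Hodge theory and multiplier ideals}

This section collects the facts that we need about twisted Hodge modules on the flag variety. Throughout, $\Gh$ is an arbitrary connected complex reductive group, and $\Th$, $W$, $\rho$ and $\mc{B}$ are as in the introduction.

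\subsection{Twisted differential operators}

We follow the conventions of \cite{DMB}. Let $x_0 \in \mc{B}$ be the point whose stabilizer contains $\Th$ and the negative root subgroups. For $\lambda \in \mb{X}^*(\Th)$, let $\mc{O}(\lambda)$ be the equivariant line bundle whose fiber at $x_0$ has weight $\lambda$. If $U$ is the group generated by the positive root subgroups, then $U \cdot x_0$ is open in $\mc{B}$. Over this open set, $\mc{O}(\lambda)$ is trivialized by a $U$-invariant section $\mathbf{e}_\lambda$ of weight $\lambda$.

Each $\tau \in \mb{X}^*(\Th) \otimes \mb{R}$ determines a sheaf $\mc{D}_\tau$ of twisted differential operators on $\mc{B}$, normalized so that $\mc{O}(\lambda)$ is a $\mc{D}_{\lambda + \rho}$-module. Tensoring with $\mc{O}(\lambda)$ takes $\mc{D}_\tau$-modules to $\mc{D}_{\tau + \lambda}$-modules. We call $\tau$ \emph{strictly dominant} if $\langle \tau, \check\alpha \rangle > 0$ for every simple coroot $\check\alpha$.

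\begin{thm}[{\cite{BB}}] \label{thm:BB}
If $\tau$ is strictly dominant, then every quasi-coherent $\mc{D}_\tau$-module is generated by its global sections.
\end{thm}

\subsection{Multiplier ideals}

Let $s$ be a non-zero section of a line bundle on a smooth irreducible variety, and let $c > 0$. The \emph{multiplier ideal} $\mc{J}(s^c)$ is the coherent ideal sheaf of functions $f$ for which $|f|^2/|s|^{2c}$ is locally integrable. We will use the following standard properties (see \cite[Chapter 9]{Laz}).
\begin{enumerate}
\item[(J1)] The ideal $\mc{J}(s^c)$ depends only on the divisor $c \cdot \mathrm{div}(s)$. In particular, it is preserved by any automorphism that preserves $\mathrm{div}(s)$.
\item[(J2)] It contains the ideal of $s^{\lceil c \rceil}$, and so it is trivial where $s \neq 0$.
\item[(J3)] We have $\mc{J}(s^{t}) = \mc{J}(s^c)$ for all $t \geq c$ sufficiently close to $c$.
\item[(J4)] Its formation commutes with smooth pullback.
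\end{enumerate}

\subsection{The lowest piece of the Hodge filtration}

Let $\mhm(\mc{D}_\tau)$ be the category of twisted complex mixed Hodge modules of \cite[\S 2]{DV}. Its objects are the mixed Hodge modules on the base affine space $\widetilde{\mc{B}} \to \mc{B}$ whose underlying $\mc{D}$-module comes from a $\mc{D}_\tau$-module on $\mc{B}$. The Hodge filtration of such an object $\mc{M}$ descends to a filtration $F_\bullet \mc{M}$ by coherent sheaves on $\mc{B}$, compatibly with tensoring by line bundles. We write $F_{\min}\mc{M}$ for its first non-zero piece.

\begin{thm}[{\cite[Theorem 1.6]{DV}}] \label{thm:DV}
Suppose that $\tau$ is dominant and that $\mc{M} \in \mhm(\mc{D}_\tau)$ is generated by global sections as a $\mc{D}_\tau$-module. Then the Hodge filtration is generated by global sections over $F_\bullet \mc{D}_\tau$. In particular, $F_{\min}\mc{M}$ is a globally generated $\mc{O}_{\mc{B}}$-module.
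\end{thm}

Multiplier ideals occur as lowest pieces in the following way.

\begin{prop} \label{prop:lowest}
Let $\kappa, \lambda \in \mb{X}^*(\Th)$, let $s$ be a non-zero section of $\mc{O}(\kappa)$, and let $c > 0$ be rational. There is an object $\mc{M} \in \mhm(\mc{D}_{\lambda + \rho - c\kappa})$ such that
\[ F_{\min}\mc{M} \cong \mc{O}(\lambda) \otimes \mc{J}(s^{c - \eta}) \quad \text{for $0 < \eta \ll 1$.} \]
\end{prop}

\begin{proof}
Regard $s$ as a regular function on $\widetilde{\mc{B}}$, homogeneous of weight $\kappa$ along the fibers. The $\mc{D}$-module $\mc{O}_{\widetilde{\mc{B}}}[s^{-1}]s^{-c}$ underlies a complex mixed Hodge module, namely the $*$-extension of a rank one unitary local system. The first non-zero piece of its Hodge filtration is $\mc{J}(s^{c - \eta})s^{-c}$, by \cite{BS} or \cite[Proposition 9.1]{MP}. Since $s^{-c}$ is homogeneous of weight $-c\kappa$, this module defines an object of $\mhm(\mc{D}_{\rho - c\kappa})$. By (J4), the lowest piece of that object is isomorphic to the ideal $\mc{J}(s^{c - \eta})$ on $\mc{B}$. Tensoring with $\mc{O}(\lambda)$ gives $\mc{M}$.
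\end{proof}

\section{Proofs of the main results}

All of the results in the introduction are deduced from the next theorem. In it, $T$ is any torus with a homomorphism $T \to \Th$, and $p$ is the induced map on real weights.

\begin{thm} \label{thm:body}
Let $s \in \Gamma(\mc{B}, \mc{O}(\kappa))$ be a non-zero $T$-eigenvector of weight $\chi_s$. Let $c > 0$ be rational and let $\lambda \in \mb{X}^*(\Th)$. Assume that
\[ \tau = \lambda + \rho - c\kappa \]
is strictly dominant, and set $\mc{F} = \mc{O}(\lambda) \otimes \mc{J}(s^c)$. Then
\begin{enumerate}
\item $\mc{F}$ is globally generated, and
\item every weight of $T$ on $\Gamma(\mc{B}, \mc{F})$ lies in $c\chi_s + p(\Conv(W(\tau + \rho)))$.
\end{enumerate}
\end{thm}

The second assertion rests on an elementary scaling estimate.

\begin{lem} \label{lem:scaling}
Give the coordinates $z_1, \ldots, z_d$ on $\mb{C}^d$ degrees $a_1, \ldots, a_d \geq 0$. Let $f$ and $h$ be non-zero polynomials that are homogeneous for this grading, with $f \in \mc{J}(h^c)$. Then
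\[ \deg f - c \deg h + \sum_i a_i \geq 0. \]
\end{lem}

\begin{proof}
Denote the left hand side by $e$. For $0 < r \leq 1$, let $I(r)$ be the integral of $|f|^2/|h|^{2c}$ over the compact polydisc $\{|z_i| \leq r^{a_i}\}$. By hypothesis $0 < I(1) < \infty$. The substitution $z_i \mapsto r^{a_i}z_i$ gives $I(r) = r^{2e}I(1)$. Since all $a_i \geq 0$, we also have $I(r) \leq I(1)$. So $e \geq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:body}]
By (J3), we can choose a rational $c' > c$ such that $\mc{J}(s^t) = \mc{J}(s^c)$ for $c \leq t \leq c'$ and such that $\tau' = \lambda + \rho - c'\kappa$ is still strictly dominant. Proposition \ref{prop:lowest}, applied to $c'$, gives $\mc{M} \in \mhm(\mc{D}_{\tau'})$ with $F_{\min}\mc{M} \cong \mc{F}$. Theorems \ref{thm:BB} and \ref{thm:DV} now imply (1).

For (2), note first that $T$ acts on $\Gamma(\mc{B}, \mc{F})$ by (J1). Let $\sigma$ be an eigenvector of weight $\chi$. Let $y$ be a cocharacter of $T$, and write $\hat y$ for its image in $\mb{X}_*(\Th)$. It suffices to show that
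\begin{equation} \label{eq:support}
\langle \chi - c\chi_s, y \rangle \leq \max_{w \in W} \langle w(\tau + \rho), \hat y \rangle,
\end{equation}
since a compact convex set is determined by its support function on rational directions. The inequality involves only the action of the one-parameter subgroup $\hat y$. After conjugating $\hat y$ by an element of the normalizer of $\Th$, and translating $s$ and $\sigma$ by the same element, we may therefore assume that $\hat y$ is dominant.

The exponential map gives coordinates $z_\beta$ on $U \cdot x_0$, indexed by the positive roots, such that $z_\beta$ has weight $-\beta$. Give $z_\beta$ the degree $\langle \beta, \hat y \rangle \geq 0$. These degrees sum to $\langle 2\rho, \hat y \rangle$. Write $\sigma = f\mathbf{e}_\lambda$ and $s = h\mathbf{e}_\kappa$. Then $f$ and $h$ are homogeneous, with
\[ \deg f = \langle \lambda, \hat y \rangle - \langle \chi, y \rangle, \qquad \deg h = \langle \kappa, \hat y \rangle - \langle \chi_s, y \rangle, \]
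and $f \in \mc{J}(h^c)$. Lemma \ref{lem:scaling} yields
\[ \langle \chi - c\chi_s, y \rangle \leq \langle \lambda - c\kappa + 2\rho, \hat y \rangle = \langle \tau + \rho, \hat y \rangle, \]
which proves \eqref{eq:support}.
\end{proof}

\subsection{Branching}

\begin{proof}[Proof of Theorem \ref{thm:branching}]
Put $\kappa = m(\lambda + \rho)$. By complete reducibility, there is a $B$-eigenvector $s \in \Gamma(\mc{B}, \mc{O}(\kappa))$ of weight $m\mu$ that does not vanish identically on $Y$. Fix a rational $\epsilon \in (0, 1)$ and apply Theorem \ref{thm:body} with $c = (1 - \epsilon)/m$. The parameter is $\tau = \epsilon(\lambda + \rho)$, which is strictly dominant.

The subspace
\[ E = \Gamma(\mc{B}, \mc{O}(\lambda) \otimes \mc{J}(s^c)) \subset \Gamma(\mc{B}, \mc{O}(\lambda)) \]
is $B$-stable by (J1). By (J2) and Theorem \ref{thm:body}(1), it generates $\mc{O}(\lambda)$ at any point of $Y$ where $s \neq 0$. So its image in $V_Y(\lambda)$ is a non-zero $B$-submodule, and therefore contains a $B$-eigenvector. The weight $\mu'$ of this eigenvector is both a highest weight of $V_Y(\lambda)$ and a weight of $E$. Theorem \ref{thm:body}(2) gives
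\[ \mu' - (1 - \epsilon)\mu \in p\big(\Conv(W(\rho + \epsilon(\lambda + \rho)))\big). \]
There are only finitely many possibilities for $\mu'$, so one of them occurs for a sequence of $\epsilon$ tending to $0$. For this one, $\mu' - \mu \in p(\Conv(W\rho))$. Since $-\rho \in W\rho$, the theorem follows.
\end{proof}

\subsection{Linear actions}

We compactify $V$ to a product of projective lines, which is a flag variety. Only the torus $T$ acts on this compactification, so we will use it just to locate the generators of an ideal.

\begin{lem} \label{lem:generators}
Let $s \in \mb{C}[V]$ be a non-zero $T$-eigenvector of weight $\gamma$. Let $c > 0$ and $\epsilon \in (0, 1)$ be rational. Then the ideal $\mc{J}(s^c) \subset \mb{C}[V]$ is generated by $T$-eigenvectors whose weights lie in
\[ c\gamma - \sum_j [-\epsilon, 1]\, w_j. \]
\end{lem}

\begin{proof}
Choose linear coordinates $x_1, \ldots, x_N$ on $V$ with weights $w_1, \ldots, w_N$. Let $\Gh = \GL_2^N$, so that $\mc{B} = (\mb{P}^1)^N$. Write a weight of $\Th$ as $(a_j, b_j)_j$. The $j$th factor of $\mc{B}$ has homogeneous coordinates $u_j$ and $u_j'$, of weights $(1, 0)$ and $(0, 1)$ for the $j$th factor of $\Gh$. Define $T \to \Th$ by
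\[ p\big((a_j, b_j)_j\big) = \sum_j b_j w_j. \]
Setting $x_j = u_j'/u_j$ identifies $V$, equivariantly for $T$, with the open set $\{u_1 \cdots u_N \neq 0\}$.

Let $l_j$ be the degree of $s$ in $x_j$, and let $\bar s = s \prod_j u_j^{l_j}$ be the homogenization of $s$. Choose integers $d_j \geq cl_j$. Choose $m \geq 1$ such that $mc$ and all of the numbers $n_j = m(d_j + 1 - \epsilon - cl_j) > 0$ are integers. Then
\[ s' = \bar s^{\,mc} \prod_j u_j^{n_j} \]
is a section of $\mc{O}(\kappa)$ for $\kappa = (m(d_j + 1 - \epsilon), 0)_j$, and it has $T$-weight $mc\gamma$. Apply Theorem \ref{thm:body} to $s'$, with exponent $1/m$ and $\lambda = (d_j, 0)_j$. As $\rho = (\frac{1}{2}, -\frac{1}{2})_j$, we have
\[ \tau = (\epsilon - \tfrac{1}{2}, -\tfrac{1}{2})_j, \qquad \tau + \rho = (\epsilon, -1)_j. \]
So $\tau$ is strictly dominant, and $p(\Conv(W(\tau + \rho))) = \sum_j [-1, \epsilon]\, w_j$. The theorem says that $\mc{O}(\lambda) \otimes \mc{J}((s')^{1/m})$ is generated by global $T$-eigensections with weights in $c\gamma + \sum_j [-1, \epsilon]\, w_j$. Now restrict to $V$. There the multiplier ideal becomes $\mc{J}(s^c)$ by (J1), and $\mc{O}(\lambda)$ is trivialized by $\prod_j u_j^{d_j}$, which has $T$-weight zero.
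\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zonotope}]
The set $S(X) + Z(V)$ is closed, because $S(X)$ is discrete and $Z(V)$ is compact. Since $S(X)$ is a semigroup, the points $c\gamma$ with $\gamma \in S(X)$ and $c \in \mb{Q}_{>0}$ are dense in $\Sigma(X)$. So it is enough to treat such a point.

By complete reducibility, there is a homogeneous $B$-eigenvector $s \in \mb{C}[V]$ of weight $\gamma$ that does not vanish identically on $X$. By (J1), the ideal $J = \mc{J}(s^c)$ is homogeneous and $B$-stable. By (J2), its image $\bar J$ in $\mb{C}[X]$ is non-zero. Let $k$ be the smallest degree with $\bar J_k \neq 0$. Then $\bar J_k$ is a finite-dimensional $B$-module, so it contains a $B$-eigenvector. The weight $\gamma'$ of this eigenvector belongs to $S(X)$.

Fix a rational $\epsilon \in (0, 1)$ and take generators of $J$ as in Lemma \ref{lem:generators}. We may assume them homogeneous, since their homogeneous components lie in $J$ and have the same $T$-weights. The generators of degree less than $k$ vanish on $X$, by the choice of $k$. Hence $\bar J_k$ is spanned by the images of the generators of degree exactly $k$, and so
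\[ c\gamma - \gamma' \in \sum_j [-\epsilon, 1]\, w_j. \]
The weight $\gamma'$ was chosen independently of $\epsilon$. Letting $\epsilon \to 0$ gives $c\gamma - \gamma' \in Z(V)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
Let $\mu \in \Delta(X)$. Apply Theorem \ref{thm:zonotope} to the group $G \times \mb{C}^\times$, where the second factor records the degree, and to the point $(k\mu, k)$. We obtain a highest weight $\mu'$ of some $\mb{C}[X]_{k'}$ and numbers $t_j \in [0, 1]$ with
\[ k\mu - \mu' = \sum_j t_j w_j, \qquad k - k' = \sum_j t_j. \]
Let $w \in \{w_1, \ldots, w_N\}$ be a highest weight of $\mb{C}[X]_1$. As $\mb{C}[X]$ is a domain, $\mu'' = \mu' + (k - k')w$ is a highest weight of $\mb{C}[X]_k$. Finally, $k\mu - \mu'' = \sum_j t_j(w_j - w)$ has norm at most $N\delta$.
\end{proof}

\subsection{Kronecker coefficients}

For the rest of the paper, $G$, $V$, $\Lambda$ and $X$ are as in Theorem \ref{thm:kronecker}. Let $e_1, \ldots, e_n$ be the standard basis of $\mb{Z}^n$. The weights of $V^*$ are the triples $(e_i, e_j, e_l)$, each with multiplicity one. The degree zero sublattice $\Lambda_0 \subset \Lambda$ has rank $r = 3(n - 1)$ and basis
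\[ \mc{U} = \{ (e_i - e_1, 0, 0),\ (0, e_i - e_1, 0),\ (0, 0, e_i - e_1) \mid 2 \leq i \leq n \}. \]
To correct the error in Theorem \ref{thm:zonotope}, we multiply by highest weight vectors of small degree whose weights can be moved along $\mc{U}$.

\begin{lem} \label{lem:moves}
There are triples $b_u \in \Lambda$ for $u \in \mc{U}$, independent of $X$, such that $b_u$ and $b_u + u$ both lie in $S(X)$. The degree $M$ of $b = \sum_u b_u$ satisfies $M \leq 3n^2$.
\end{lem}

\begin{proof}
We first claim that a triple in $S(V)$ lies in $S(X)$ whenever one of its partitions has at most two rows. By symmetry, suppose that it is the third. A highest weight vector of this weight involves only the first two slices of a tensor in the third direction. So it is a non-zero polynomial on pairs of $n \times n$ matrices. A general such pair can be simultaneously diagonalized by $\GL_n \times \GL_n$. The corresponding tensor is then a sum of $n$ decomposable tensors, and hence a limit of $G$-translates of the unit tensor. It therefore lies in $X$, which proves the claim.

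Next, let $\alpha$ and $\alpha'$ be partitions of $m \geq 2$. The representation of the symmetric group $S_m$ induced from the trivial representation of $S_{m - 1}$ is the sum of the irreducibles labelled $(m)$ and $(m - 1, 1)$. By the branching rule,
\begin{equation} \label{eq:standard}
g(\alpha', \alpha, (m - 1, 1)) = \#\{ \zeta \vdash m - 1 \mid \zeta \subset \alpha,\ \zeta \subset \alpha' \} - \delta_{\alpha, \alpha'}.
\end{equation}
Put $\alpha^{(2)} = (3, 1)$ and $\alpha^{(i)} = (3, 1^{i - 2})$ for $3 \leq i \leq n$, and let $m_i = |\alpha^{(i)}|$. Each $\alpha^{(i)}$ has two removable boxes. Moreover, $\alpha^{(i)} + e_i - e_1$ equals $(2, 2)$ for $i = 2$ and $(2, 1^{i - 1})$ for $i \geq 3$. So it is a partition with at most $n$ rows, obtained from $\alpha^{(i)}$ by moving one box. For $u = (e_i - e_1, 0, 0)$, set
\[ b_u = \big(\alpha^{(i)}, \alpha^{(i)}, (m_i - 1, 1)\big). \]
By \eqref{eq:standard}, both $b_u$ and $b_u + u$ have Kronecker coefficient $1$, and by the claim they lie in $S(X)$. For the remaining $u \in \mc{U}$, define $b_u$ by permuting the three factors cyclically. Then
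\[ M = 3\sum_{i = 2}^n m_i = \tfrac{3}{2}(n^2 + 3n - 2) \leq 3n^2. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kronecker}]
Set $\Xi = n^2 b$. This is an element of $S(X)$ of degree $n^2M \leq 3n^4$.

Let $\xi \in \Lambda \cap (\Xi + \Sigma(X))$. By Theorem \ref{thm:zonotope}, we can write
\[ \xi = \Xi + \gamma + z \quad \text{with $\gamma \in S(X)$ and $z \in \Lambda \cap Z(V)$.} \]
Each of the $3n$ coordinates is equal to $1$ on exactly $n^2$ of the weights of $V^*$, and to $0$ on the others. So the coordinates of $z$ are integers in $[0, n^2]$. If $q \geq 0$ is the degree of $z$, it follows that
\[ z = q(e_1, e_1, e_1) + \sum_{u \in \mc{U}} z_u u \quad \text{with integers $0 \leq z_u \leq n^2$.} \]
Hence
\[ \xi = \gamma + q(e_1, e_1, e_1) + \sum_{u \in \mc{U}} \big( z_u(b_u + u) + (n^2 - z_u)b_u \big). \]
We have $(e_1, e_1, e_1) \in S(X)$, because $V^*$ is irreducible and $X \neq 0$. By Lemma \ref{lem:moves}, every term on the right is therefore in $S(X)$. This proves (1).

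For (2), let $\Sigma_k$ be the slice of $\Sigma(X)$ in degree $k$, and let $P(k) = \#(\Lambda \cap \Sigma_k)$. Let $C = \sum_{u} [0, 1]\,u$ be the closed fundamental parallelepiped of $\Lambda_0$, and normalize volumes so that $C$ has volume $1$. By Lemma \ref{lem:moves} and convexity, $b + C \subset \Sigma_M$. In particular, $\Sigma_k$ has volume $vk^r$ for some $v > 0$. We claim that
\begin{equation} \label{eq:count}
v(k - M)^r \leq P(k) \leq v(k + M)^r \quad \text{for all integers $k \geq M$.}
\end{equation}
For the upper bound, the sets $\xi + b + C$ with $\xi \in \Lambda \cap \Sigma_k$ have disjoint interiors and lie in $\Sigma_{k + M}$. For the lower bound, let $y \in \Sigma_{k - M}$. Then $y + b + C$ lies in $\Sigma_k$ and contains a point $\xi \in \Lambda$. So the $P(k)$ sets $\xi - b - C$ cover $\Sigma_{k - M}$.

Since $(n - 1)(n^2 + 2) \leq n^3$, we have $r(n^2 + 2)M \leq 9n^5$. There is nothing to prove if $k \leq 9n^5$, so we may assume that $k \geq (n^2 + 1)M$. The number of points of degree $k$ in $\Lambda \cap (\Xi + \Sigma(X))$ is $P(k - n^2M)$. By \eqref{eq:count} and Bernoulli's inequality,
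\[ \frac{P(k - n^2M)}{P(k)} \geq \left( 1 - \frac{(n^2 + 2)M}{k + M} \right)^r \geq 1 - \frac{r(n^2 + 2)M}{k} \geq 1 - \frac{9n^5}{k}. \]
As $\Xi + \Sigma(X) \subset \Sigma(X)$, this proves (2).
\end{proof}

\end{document}
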